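\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{Which Bayesian Games Have $\epsilon$-equilibria?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We determine all finite games that have measurable $\epsilon$-equilibria for every positive $\epsilon$, whatever the common prior, the information and the private costs of the players. They are the games that split into supermodular parts, weighted pairwise zero-sum parts, and weighted potential parts with adversaries who do not interact. For every other game there are private costs and a common prior with finite information sets under which there is no Borel measurable $\epsilon$-equilibrium for small $\epsilon$, although non-measurable equilibria exist. Almost every entry game of three firms is of this second kind.

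{\bf Key words}: Bayesian games, equilibrium existence, supermodular games, potential games, zero-sum games, non-amenable semi-group action

\section{Introduction}

In a Bayesian game nature draws a point from a probability space, each player learns something about that point, and then all choose actions. Measurable strategies form a {\em Harsanyi $\epsilon$-equilibrium} if no player can raise its expected payoff, integrated over the whole space, by more than $\epsilon$. This asks very little, since any behaviour is tolerated on a set of small measure. A {\em Bayesian equilibrium} asks instead for optimal behaviour at each information set, and when these sets are finite it makes sense without measurability.

The model is due to J. Harsanyi (1967). P. Milgrom and R. Weber (1985) proved that equilibria exist when the prior is absolutely continuous with respect to the product of its marginals. Without that assumption R. Simon (2003) found a game with no measurable equilibrium, and Z. Hellman (2014) one with no measurable strategies that are approximately optimal at every information set. R. Simon and G. Tomkowicz (2018) then showed that even Harsanyi $\epsilon$-equilibria may be missing. Their game has three players. Simon and Tomkowicz (2023) give one with two, and Batu, Simon and Tomkowicz (2021) describe one built on a group action. In all these examples the payoffs were designed for the purpose. They do not tell us whether the games that people actually study are affected.

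Existence can be secured in two ways. One is to restrict the information, as in Hellman and Levy (2017, 2022) and Jacobovic, Levy and Solan (2026). The other is to leave the information arbitrary and restrict the payoffs. This has been done for supermodular games by Vives (1990) and Van Zandt (2010), for zero-sum and monotone games by Mamer and Schilling (1986) and Ui (2016), and for games with a concave potential by Einy and Haimanko (2020). These results rest on order, convexity or maximisation, and not on the full strength of Brouwer's theorem. Is there any other reason why a game should have approximate equilibria under all information structures?

We show that there is none. Fix a finite game, with any number of players and actions and with payoffs that may depend on a state of nature. Let the players have arbitrary information and arbitrary private costs for their own actions. We attach to the game a finite labelled graph, and prove that {\em Harsanyi $\epsilon$-equilibria always exist if and only if each strong component of this graph is complementary, zero-sum or potential}, in a sense defined in the next section. The third class is wider than the class of potential games. It contains the adversarial team games of von Stengel and Koller (1997) and all $2\times m$ bimatrix games.

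It follows that the phenomenon found by Simon and Tomkowicz is the usual one among payoff structures. Apart from the $2\times m$ case, a generic game escapes it only by being supermodular. It occurs in almost every entry game of three firms and in a zero-sum game between two teams of two. It occurs in every smooth Cournot oligopoly with strategic substitutes and at least three firms, unless demand is linear or exponential.

Several ideas are borrowed. The final obstruction is the parity rule of Simon and Tomkowicz (2018). Closing a set of interactions under simulation is the method of dichotomy theorems since Schaefer (1978). Lemma 6 carries over to measure spaces a device that Bernasconi and Castiglioni (2026) used to prove min-max optimisation computationally hard. Bernasconi et al.\ (2026) and Anagnostides et al.\ (2026) extended that hardness to team games, a step which Lemma 5 parallels. Those papers concern finite dimensional problems, which always have solutions. On the positive side, adversaries are eliminated in the spirit of Anagnostides et al.\ (2023) and Hollender, Maystre and Nagarajan (2024), and a scalar reaction function is integrated as in Dubey, Haimanko and Zapechelnyuk (2006).

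The second section defines the games and the condition. The third proves that the condition is necessary (Theorem 1) and the fourth that it is sufficient (Theorem 2). The fifth gives applications and the sixth some open questions.

\section{The Games}

A {\em base game} $u$ consists of players $1,\dots,n$, finite action sets $A_i$ with product $A$, a finite set $S$ of states, and payoffs $u_i:A\times S\to\R$. Functions of actions are extended multilinearly to mixed actions.

A {\em Bayesian game based on $u$} consists of a probability space $\Omega$, whose measure is the common prior, a random state $s:\Omega\to S$, and for each player a sigma algebra $\cF_i$ and a bounded $\cF_i$-measurable {\em private benefit} $b_i:\Omega\to\R^{A_i}$. Player $i$ receives
$$u_i(a,s)+b_i(a_i).$$
A negative benefit is a cost. The game is {\em locally finite} if $\Omega$ is a standard Borel space, each $\cF_i$ is generated by a Borel map with finite fibres (the information sets), and each $b_i$ takes finitely many values.

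A strategy $\sigma_i$ is an $\cF_i$-measurable map to the mixed actions of player $i$. Put
$$U_i(\sigma)(a_i)=b_i(a_i)+\E[u_i(a_i,\sigma_{-i},s)\mid\cF_i].$$
The most that player $i$ can gain by deviating is its {\em regret}, the expectation of $\max_{a_i}U_i(\sigma)(a_i)-\ip{\sigma_i}{U_i(\sigma)}$. From now on an $\epsilon$-equilibrium means a Harsanyi $\epsilon$-equilibrium, a profile in which every regret is at most $\epsilon$.

A {\em switch} of player $i$ is a pair $e=(e^-,e^+)$ of distinct actions of $i$, one orientation being chosen for each unordered pair. For a function $\phi$ of the actions, $\Delta_e\phi$ is its value at $a_i=e^+$ minus its value at $a_i=e^-$. Let $e$ and $f$ be switches of different players $i$ and $j$. A {\em context} $c$ consists of a state and of actions for the remaining players. Define
$$w_c(e,f)=\Delta_e\Delta_f\,u_j(c).$$
This is the change in the gain of $j$ from making the switch $f$ that is caused by $i$ making the switch $e$. The {\em switch graph} has the switches as vertices, and an arrow $e\to f$ labelled $w_c(e,f)$ for each context in which this number is not zero. A {\em component} is a maximal strongly connected set of vertices.

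{\bf Definition:} A component $C$ is
\begin{itemize}
\item {\em complementary} if the product of the labels along every closed directed walk in $C$ is positive;
\item {\em zero-sum} if there are weights $\lambda_e>0$ with $\lambda_f\,w_c(e,f)=-\lambda_e\,w_c(f,e)$;
\item {\em potential} if there are real weights $\lambda_e\ne0$ with $\lambda_f\,w_c(e,f)=\lambda_e\,w_c(f,e)$, and no arrow joins two switches of negative weight.
\end{itemize}
The equations are required for all $e,f\in C$ belonging to different players and for all contexts. The base game is {\em tame} if every component is of at least one of these three kinds.

Reversing a switch changes the sign of every label at that switch, so the definition does not depend on the orientations. A component with one vertex is complementary. The weights belong to switches and not to players, and the switches of one player may have weights of both signs.

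\section{No Harsanyi $\epsilon$-equilibria}

We start with an equation that has no approximate measurable solution. Then we show that any base game which is not tame can imitate this equation.

Let $G^+$ be the free semi-group with identity on two generators $T_1,T_2$, and let $X=[0,2)^{G^+}$ with the product of uniform distributions. Let $\xi$ be the coordinate at the identity, and define the shifts by $(T_k\omega)^W=\omega^{T_kW}$. They preserve the measure, and $\xi(\omega)$, $T_1\omega$, $T_2\omega$ are independent. Let $\pi_0(t)\in\{0,1\}$ be the parity of $\lfloor t\rfloor$. Fix a smooth function $\pi:\R\to[0,1]$ of period $2$ that equals $\pi_0$ at distance $\frac1{200}$ or more from the integers. Define
$$F(x)=\pi(\xi+x\circ T_1+x\circ T_2).$$
By independence, the argument of $\pi$ is uniformly distributed modulo $2$ for every measurable $x$. The first lemma is the parity argument of Simon and Tomkowicz in the form that we need.

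{\bf Lemma 1:} $\|x-F(x)\|_1\ge\frac1{20}$ for every bounded measurable $x:X\to\R$.

{\bf Proof:} Let $y=\pi_0(\xi+x\circ T_1+x\circ T_2)$ and $\delta=\|x-y\|_1$. As $\|y-F(x)\|_1\le\frac1{100}$, it is enough to show that $\delta>\frac1{16}$. For real $t,t'$ the probability that $\pi_0(\xi+t)\ne\pi_0(\xi+t')$ is at most $|t-t'|$. Hence $y=\pi_0(\xi+y\circ T_1+y\circ T_2)$ outside a set of measure $2\delta$. With $z=(-1)^y$ this gives
$$\|z-(-1)^{\lfloor\xi\rfloor}(z\circ T_1)(z\circ T_2)\|_1\le4\delta.$$
Let $r_k$ be the $L^1$ norm of the conditional expectation of $z$ given the coordinates at words of length less than $k$. By independence $r_0\le4\delta$ and $r_{k+1}\le r_k^2+4\delta$. If $\delta\le\frac1{16}$ then $r_k\le\frac12$ for all $k$. But $r_k\to1$ by martingale convergence. \qed

It is convenient to treat approximate solutions as exact ones. Let $Y$ be a non-atomic standard probability space. All such spaces are isomorphic, and we identify $Y$ with whichever one is at hand. Let $\cA$ be the algebra of uniformly bounded sequences $(x^k)$ of measurable real functions on $Y$, two sequences being identified when their difference tends to $0$ in $L^1$. This is the real part of a quotient of a commutative $C^*$-algebra. By Gelfand's theorem it is the algebra of continuous real functions on a compact space $\cK$. Applying a continuous function to representatives amounts to applying it pointwise on $\cK$. In particular $x\le y$ on $\cK$ exactly when $\|(x^k-y^k)^+\|_1\to0$. A fixed bounded function is regarded as a constant sequence.

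For a measure preserving $\tau:Y\to Y$ put $V_\tau x=x\circ\tau$, and let $V_\tau^*$ be the adjoint on $L^2$, so that $V_\tau^*V_\tau=I$. A {\em transfer operator} is an operator $P=V_{\tau'}^*V_\tau$. It is positive, fixes constants and contracts $L^1$. So it acts on $\cA$, preserves order there and does not increase the maximum norm.

We use the following diagonal argument throughout. Take finitely many equations whose unknowns have fixed bounded ranges. If they can be satisfied by functions with arbitrarily small $L^1$ error, or in $\cA$ with arbitrarily small error in the maximum norm, then they have a solution in $\cA$.

Fix a component $C$. A {\em link} from $e$ to $f$ is a quadruple $(e,f,\alpha,\beta)$ with $e,f\in C$ and $\alpha,\beta\in\R$. Its {\em reverse} is $(f,e,\beta,\alpha)$. It is {\em concordant} if $\alpha\beta>0$, {\em discordant} if $\alpha\beta<0$, and {\em one-way} if exactly one of $\alpha,\beta$ is zero. The {\em links of the game} are the links $(e,f,w_c(e,f),w_c(f,e))$ whose two numbers are not both zero.

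A {\em network} over a set $\cL$ of links is a finite directed graph, loops and multiple edges allowed, with the following data. Each node $v$ has a switch $e(v)\in C$, a bounded measurable function $\theta_v$ on $Y$, and a bounded continuous non-decreasing {\em response} $g_v:\R\to\R$. Each edge from $v$ to $v'$ has a link $(e(v),e(v'),\alpha,\beta)\in\cL$, a weight $m>0$ and a transfer operator $P$. Given unknowns $x_v$, such an edge contributes
$$m\alpha Px_v\ \mbox{ to }v'\qquad\mbox{and}\qquad m\beta P^*x_{v'}\ \mbox{ to }v.$$
The {\em input} $h_v$ is $\theta_v$ plus all the contributions to $v$. We call $\cL$ {\em solvable} if for every network over $\cL$ the equations $x_v=g_v(h_v)$ have a solution in $\cA$. The two contributions of an edge have the same weight and adjoint operators. This is how the common prior constrains us.

{\bf Lemma 2:} If every locally finite Bayesian game based on $u$ has $\epsilon$-equilibria for all $\epsilon>0$, then the set of links of the game is solvable.

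{\bf Proof:} First we reduce to networks in which every operator is $V_\tau$ with $\tau$ invertible. By Rokhlin (1952), a measure preserving map from a standard probability space to $Y$ with non-atomic conditional measures is the first coordinate of an isomorphism onto $Y\times[0,1]$. So for each $\tau$ there is an automorphism $\hat\tau$ of $Y\times[0,1]$ whose first coordinate is $(y,t)\mapsto\tau y$. Let $J$ be the inclusion of $L^2(Y)$ in $L^2(Y\times[0,1])$, and let $Q=JJ^*$, the average over $t$. For $P=V_{\tau'}^*V_\tau$ we get $JPJ^*=Q\hat PQ$, where $\hat P=V_{\hat\tau'}^*V_{\hat\tau}$ comes from an automorphism.

Identify $[0,1]$ with the two-symbol Bernoulli shift of the free group on $k$ generators, and let $Q_k$ be the average over the generators and their inverses. On functions of mean zero this shift is a multiple of the regular representation, where the average has norm $\sqrt{2k-1}/k$ by Kesten (1959). So $Q_k\hat PQ_k\to JPJ^*$ in operator norm. An edge with the operator $Q_k\hat PQ_k$ amounts to finitely many edges with automorphisms. Replace every $P$ in this way, and every $\theta_v$ by $J\theta_v$. If $k$ is large and $x$ nearly solves the new network, then $x_v$ is close to $Jg_v(h_v(J^*x))$ in $L^2$, so $J^*x$ nearly solves the old one.

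So assume that all the maps are Borel automorphisms. We may also assume, by rounding, that each $\theta_v$ takes finitely many values, and that every node lies on an edge. Let $m_v$ be the total weight of the edges at $v$. Choose $M>\max_v\sup|g_v|$, and a bound $H$ for all $|h_v|$ when the unknowns are bounded by $M$. Put $\bar g_v=(1+g_v/M)/2$. Fix an integer $L$, and $\eta\in(0,1)$ such that each $\bar g_v$ varies by less than $1/L$ on intervals of length $\eta$. For $1\le k\le L$ let $\zeta_v(k)$ be the least $t\in[-H-1,H+1]$ with $\bar g_v(t)\ge k/L$, or $H+1$ if there is none.

Nature draws an edge with probability proportional to its weight, and independently $y\in Y$ and uniform $k,k'\in\{1,\dots,L\}$. Say that the edge goes from $v$ to $v'$, has the map $\tau$, and has a link coming from the context $c$. The owner of $e(v)$ learns only $(v,\tau y,k)$. The owner of $e(v')$, who is a different player, learns only $(v',y,k')$. The other players learn everything, and the state is that of $c$. All information sets are finite. By large negative benefits we forbid the two owners every action outside their switches, and the other players every action except the one in $c$. In an $\epsilon$-equilibrium forbidden actions then have probability at most $\epsilon$. Replacing them by permitted ones leaves an $O(\epsilon)$-equilibrium.

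In such a profile let $(1+x_v(y)/M)/2$ be the probability of $e(v)^+$ at $(v,y,k)$, averaged over $k$. The player at $(v,y,k)$ gives probability $m/m_v$ to an edge of weight $m$ at $v$. So its gain from the switch $e(v)$, before benefits, is $\gamma_v+(h_v(y)-\theta_v(y))/(2Mm_v)$, where $\gamma_v$ is a constant independent of the strategies. Give $e(v)^-$ the benefit $0$ and $e(v)^+$ the benefit $-\gamma_v+(\theta_v(y)-\zeta_v(k))/(2Mm_v)$. The gain becomes
$$\frac{h_v(y)-\zeta_v(k)}{2Mm_v}.$$
The numerator is at least $\eta$ if $k\le L\bar g_v(h_v(y))-1$, and at most $-\eta$ if $k\ge L\bar g_v(h_v(y))+1$. Therefore $\|x_v-g_v(h_v)\|_1\le4M/L+O(\epsilon)$. Let $\epsilon\to0$ and then $L\to\infty$. \qed

{\em Until Theorem 1 we assume that the set of links of the game is solvable.} Networks are finite, so by Zorn's Lemma this set lies in a maximal solvable set $\cL^*$. The {\em product} of consecutive links $(e,f,\alpha_1,\beta_1)$ and $(f,f',\alpha_2,\beta_2)$ is $(e,f',\alpha_1\alpha_2,\beta_1\beta_2)$. The next lemma says when intermediaries can pass on an influence without disturbing it.

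{\bf Lemma 3:} (i) $\cL^*$ is closed under reversal, and under positive multiples and limits of the pair $(\alpha,\beta)$.

(ii) If $\ell_1,\ell_2,\ell_3\in\cL^*$ are consecutive and $\ell_2$ is discordant, then $\ell_1\ell_2\ell_3\in\cL^*$.

(iii) If $\ell_1,\ell_2\in\cL^*$ are consecutive, and either both are concordant or one is one-way, then $\ell_1\ell_2\in\cL^*$.

{\bf Proof:} By maximality it suffices to solve a network that uses the new link as well as those of $\cL^*$. For (i) we turn edges round, change weights, or use the uniform continuity of the responses. For (ii) and (iii) we replace each edge carrying the new link by a path. Say that the edge goes from $v$ to $v'$ with weight $m$ and operator $P=V_{\tau'}^*V_\tau$. Let $(\alpha_k,\beta_k)$ be the numbers of $\ell_k$. New nodes have $\theta=0$.

(ii) Use a path $v,1,2,v'$ with the links $\ell_1,\ell_2,\ell_3$, the weights $m|\alpha_2\beta_2|,1,1$ and the operators $P,I,I$. The new inputs are $h_1=\beta_2(x_2-x_2^*)$ and $h_2=\alpha_2(x_1-x_1^*)$, where
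$$x_2^*=m\alpha_1\alpha_2Px_v,\qquad x_1^*=-\beta_3x_{v'}/\alpha_2.$$
As the old responses are bounded, there is a constant $B$ with $|x_1^*|,|x_2^*|\le B-1$ in any solution. Let both new responses be $t\mapsto Kt$ truncated to $[-B,B]$, with $K$ large. Suppose that $|x_1|=B$ at a point of $\cK$. Then at this point $x_2={\rm sign}(\alpha_2)x_1$, and so $x_1={\rm sign}(\beta_2)x_2=-x_1$, which is absurd. The same applies to $x_2$. So nothing is truncated, and $x_k=x_k^*+O(1/K)$ for $k=1,2$. Up to $O(1/K)$ the path contributes $m\alpha_1\alpha_2\alpha_3Px_v$ to $v'$ and $m\beta_1\beta_2\beta_3P^*x_{v'}$ to $v$. Let $K\to\infty$.

(iii) Use a path through one new node, with the links $\ell_1,\ell_2$, the operators $V_\tau,V_{\tau'}^*$ and weights satisfying $m_1m_2=m$. Let the new response be the identity on the range of its input $m_1\alpha_1V_\tau x_v+m_2\beta_2V_{\tau'}x_{v'}$. The path makes the required contributions, and in addition contributes $m_1^2\alpha_1\beta_1x_v$ to $v$ and $m_2^2\alpha_2\beta_2x_{v'}$ to $v'$. If one link is one-way, one of these terms vanishes and the other can be made arbitrarily small.

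If both links are concordant, each old node has the input $h_v+\rho_vx_v$ for some constant $\rho_v\ge0$. The map $t\mapsto t+\rho_vg_v(t)$ is an increasing homeomorphism of $\R$, so $\hat g_v(t+\rho_vg_v(t))=g_v(t)$ defines a response $\hat g_v$ with the same range. Use it in place of $g_v$. If $x_v=\hat g_v(h_v+\rho_vx_v)$, write $h_v+\rho_vx_v=t+\rho_vg_v(t)$. Then $x_v=g_v(t)$, and so $t=h_v$. \qed

A {\em walk} of links is a sequence of consecutive links. Any imbalance between the two directions round a closed walk, however slight, can be amplified until the influence goes one way only.

{\bf Lemma 4:} If $C$ is not complementary, there are numbers $\mu_e>0$ such that $\mu_f|\alpha|=\mu_e|\beta|$ for every link $(e,f,\alpha,\beta)$ of the game.

{\bf Proof:} First, $\cL^*$ contains no one-way link. For suppose that $(e,f,\alpha,0)\in\cL^*$ with $\alpha\ne0$. As $C$ is strongly connected and has a negative closed directed walk, there are directed walks of both signs from $f$ to $e$. By (i) and (iii), both $(e,e,1,0)$ and $(e,e,-1,0)$ are in $\cL^*$. Write $\pi=g_+-g_-$ on $[0,4]$, where $g_\pm$ are responses that are constant on each side of this interval. Form a network with two nodes, the responses $g_+$ and $g_-$, and the same input
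$$h=\xi+(V_{T_1}+V_{T_2})(x_+-x_-).$$
In a solution, $x=x_+-x_-=(g_+-g_-)(h)$ has values in $[0,1]$. So $h$ has values in $[0,4]$ and $x=F(x)$, contrary to Lemma 1.

Now consider closed walks of concordant and discordant links of $\cL^*$. The {\em ratio} of such a walk is the product of the numbers $|\beta/\alpha|$. Suppose that some ratio is not $1$, and take a shortest such walk. Its length is at most two. Otherwise we could merge a discordant link with its two neighbours by (ii), or merge two concordant links by (iii). Doubling and reversing if necessary, we have a closed walk $\ell_1,\ell_2$ of ratio less than $1$. We may assume that either $\ell_2$ is discordant or both links are concordant. By (ii) or (iii) and induction, $(\ell_1\ell_2)^k\ell_1\in\cL^*$ for all $k$. Scaled so that $|\alpha|=1$, these links accumulate at a one-way link, which is impossible.

So every ratio is $1$. Define $\mu_e$ as the product of the numbers $|\beta/\alpha|$ along any walk of links of the game from a fixed switch to $e$. \qed

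There remain the components in which all influences are reciprocal up to sign. These behave like a contest between two teams. We show that if both teams interact internally, they can imitate any smooth min-max problem.

A {\em term} is an expression built from unknowns $z_k$ and fixed bounded measurable functions on $Y$ by applying smooth functions $\R^m\to\R$ and transfer operators. Terms can be evaluated on functions and in $\cA$. On bounded sets they are bounded and Lipschitz for the maximum norm. If $\Phi(z)$ is the integral of a term, the chain rule gives terms $\partial_k\Phi$ such that the derivative of $\Phi$ in a bounded direction $\delta$ is $\sum_k\E[\partial_k\Phi(z)\,\delta_k]$. A {\em saddle problem} consists of such a $\Phi$ and, for each unknown, a compact interval and a sign $\kappa_k=\pm1$. With $\Pi_k$ the truncation to the $k$th interval, a {\em solution} is a solution in $\cA$ of
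$$z_k=\Pi_k\big(z_k+\kappa_k\,\partial_k\Phi(z)\big)\quad\mbox{for all }k.$$

{\bf Lemma 5:} Suppose that some walk of links of the game consists of a concordant link, then an odd number of discordant links, then a concordant link. Then every saddle problem has a solution.

{\bf Proof:} By Lemma 3(ii) the discordant links merge into one discordant link $\ell=(e,f,\alpha,\beta)\in\cL^*$. Let $\bar\ell$ be its reverse. Multiplying the two concordant links by their reverses puts $(e,e,1,1)$ and $(f,f,1,1)$ in $\cL^*$. By (ii) we may multiply links starting at $e$ by $\ell\bar\ell$ on the left, and links starting at $f$ by $\bar\ell\ell$. This multiplies both their numbers by $\alpha\beta<0$. So $\cL^*$ contains all real multiples of $(e,e,1,1)$, $(f,f,1,1)$ and $\ell$.

We use nodes of sign $+$, with the switch $e$, and nodes of sign $-$, with the switch $f$. The inputs of all nodes of sign $-$ can be multiplied by a positive constant if their responses are adjusted, so we may assume that $\beta=-\alpha$. Thus, for any real $c$, between nodes of signs $\kappa$ and $\kappa'$ we have an edge with the numbers $(c,\kappa\kappa'c)$.

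We use induction on the number of places in the term where an operator is applied to something other than an unknown. If there are none, the term is a smooth function of finitely many fixed functions and expressions $P_lz_{k(l)}$. Approximating this function in $C^1$ on a compact box changes each $\partial_k\Phi$ arbitrarily little, so we may take it to be a polynomial. A polynomial is a linear combination of powers of linear forms. So
$$\Phi=\sum_r\E\,\psi_r(t_r),\qquad t_r=\theta_r+\sum_lc_{rl}P_lz_{k(l)},$$
with polynomials $\psi_r$ of one variable. On the range of $t_r$ write $\psi_r'=g_r^+-g_r^-$ with responses $g_r^\pm$. The saddle problem becomes
$$x_r^\pm=g_r^\pm(t_r),\qquad z_k=\Pi_k\Big(z_k+\kappa_k\sum_r\sum_{l:\,k(l)=k}c_{rl}P_l^*(x_r^+-x_r^-)\Big).$$
Give $z_k$ the sign $\kappa_k$ and a loop with the numbers $(\frac12,\frac12)$, and give $x_r^\pm$ the sign $\pm$. These are then the equations of a network over $\cL^*$.

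Otherwise take an innermost such place, where an operator is applied to a term $W(z)$. Replace $W(z)$ there by a new unknown $z_0$, so that $\Phi(z)=\Psi(z,W(z))$. Give $z_0$ the sign $+$ and the interval $[-B-1,B+1]$, where $B$ bounds $|W|$. The induction hypothesis gives a solution for
$$\Phi_K(z,z_0)=\Psi(z,z_0)-\tfrac K2\,\E(z_0-W(z))^2.$$
Let $K$ exceed the bound on $|\partial_0\Psi|$. Then $\partial_0\Phi_K=\partial_0\Psi-K(z_0-W)$ points strictly inwards wherever $z_0$ is at an end of its interval. So $z_0$ is interior at every point of $\cK$. Hence $K(z_0-W)=\partial_0\Psi$ and $z_0=W+O(1/K)$. With $W_k'$ the derivative of $W$ in $z_k$,
$$\partial_k\Phi_K=\partial_k\Psi(z,z_0)+W_k'(z)^*\,\partial_0\Psi(z,z_0)=\partial_k\Phi(z)+O(1/K).$$
Let $K\to\infty$. \qed

The next lemma uses Lemma 1 twice. A maximiser and a minimiser each choose a function, and the distance between the two functions records a bit. An inner copy of $X$ forces them apart when that bit ought to be $1$. On an outer copy of $X$ the bits must then obey the parity rule. As in Bernasconi and Castiglioni (2026), a range of quadratic coefficients ensures that one of them cancels the unwanted feedback.

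{\bf Lemma 6:} There is a saddle problem with no solution.

{\bf Proof:} Let $Y=X\times X\times[-1,1]$, with points $(\omega,\omega',t)$ and $t$ uniform. Let $\E_0$ be the average over $\omega'$ and $t$. It equals $V_\tau V_\tau^*$, where $\tau$ is the projection to the first factor followed by an isomorphism onto $Y$, so it may be used in terms. Let $V_1,V_2$ be the shift operators in $\omega$, and let $\tilde F$ be the map $F$ acting in $\omega'$. Fix a smooth $\phi:\R\to[0,1]$ with bounded derivative, with $\phi(0)=0$ and $\phi=1$ on $[\frac1{6400},\infty)$. Let $R$ be a large constant.

The unknowns are $x$, of sign $+$, and $y$, of sign $-$, both with values in $[0,1]$. Put
$$d=x-y,\qquad r=\tilde F(y)-y,\qquad D=\E_0(d^2),\qquad z=\phi(RD),$$
$$h=\xi(\omega)+V_1z+V_2z,\qquad\gamma=\pi(h),\qquad\Phi=\E[\gamma\,d\,r+Rt\,d^2].$$
For any functions $x,y$, the functions $D,z,h,\gamma$ depend on $\omega$ only, $\gamma=F(z)$, and $|d|,|r|\le1$. The chain rule gives
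$$\partial_x\Phi=Md+\gamma r,\qquad-\partial_y\Phi=Md+\gamma(r-\rho),$$
where $\rho=(\tilde F'(y)-I)^*d$ and
$$M=2(Rt+N),\qquad N=R\,\phi'(RD)\,(V_1^*+V_2^*)\big(\pi'(h)\,\E_0(d\,r)\big).$$
Here we used that the operators in $\omega'$ commute with multiplication by $\gamma$. The function $N$ also depends on $\omega$ only. With $B=2\sup|\pi'|+2$ we have $|r-\rho|\le B$. Suppose now that $(x,y)$ is a solution in $\cA$, and choose representatives with values in $[0,1]$.

{\em Where $\gamma=0$ we have $z=0$.} If $Md>B\gamma$ at a point of $\cK$, then $\partial_x\Phi$ and $-\partial_y\Phi$ are both positive there. So $x=y=1$ and $d=0$, which is absurd. The case $Md<-B\gamma$ is the same. Thus $|Md|\le B\gamma$. For any functions $x,y$ and any $a>0$, the event $|Rt+N|\le a$ has conditional probability at most $a/R$ given $\omega$, and outside it $|d|\le|Md|/(2a)$. So in $\cA$
\begin{equation}\label{small}
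D\le\E_0|d|\le\frac aR+\frac{\E_0|Md|}{2a}\le\frac aR+\frac{B\gamma}{2a}.
\end{equation}
At a point of $\cK$ where $\gamma=0$, letting $a\to0$ gives $D=0$ and so $z=0$.

{\em Where $\gamma=1$ we have $z=1$.} With $a=\sqrt R$, (\ref{small}) gives $\E_0|d|\le B/\sqrt R$. Hence $|N|\le B^2\sup|\phi'|\sqrt R$, and we choose $R$ so that this is less than $R-1$. The equation for $x$ says that $x$ is the truncation to $[0,1]$ of $\tilde F(y)+(1+M)d-(1-\gamma)r$. As $\tilde F(y)$ lies in $[0,1]$,
$$|r|\le|\tilde F(y)-x|+|d|\le(2+|M|)\,|d|+1-\gamma.$$
For the representatives this holds with an error tending to $0$ in $L^1$. Multiply it by the indicator of the event $|Rt+N|\le1$, which does not involve $\omega'$, and apply $\E_0$. Outside a set of $\omega$ whose measure tends to $0$ we have $|N|\le R-1$, and then this event has conditional probability exactly $1/R$. By Lemma 1 in the variable $\omega'$, the left side becomes at least $1/(20R)$. By the Cauchy--Schwarz inequality the right side becomes at most $4\sqrt{D/R}+(1-\gamma)/R$. So in $\cA$
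$$\tfrac1{20}\le4\sqrt{RD}+1-\gamma.$$
Where $\gamma=1$ this gives $RD\ge\frac1{6400}$ and so $z=1$.

Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ within $\frac1{200}$ of the integers and to $0$ beyond $\frac1{100}$. We have shown that $|z-\gamma|\le\chi(h)$ on $\cK$. For each representative, $h$ is uniform modulo $2$, so $\|\chi(h)\|_1\le\frac1{50}$. But $\|z-\gamma\|_1=\|z-F(z)\|_1\ge\frac1{20}$ by Lemma 1. \qed

{\bf Theorem 1:} If $u$ is not tame, there is a locally finite Bayesian game based on $u$ that has no Harsanyi $\epsilon$-equilibrium for some $\epsilon>0$.

{\bf Proof:} Suppose that there is no such game, and let $C$ be a component that is not complementary. By Lemma 2 the links of the game in $C$ are solvable, so Lemma 4 provides numbers $\mu_e$. In particular each of these links is concordant or discordant. If all are discordant, $C$ is zero-sum with $\lambda=\mu$.

Otherwise fix an end $e_0$ of a concordant link. Every walk between ends of concordant links has an even number of discordant links. If not, adding a concordant link at both ends and cutting at the concordant links would give a walk as in Lemma 5, contrary to Lemma 6. So all walks from $e_0$ to a given $e$ have the same parity of discordant links. Put $\lambda_e=\mu_e$ if it is even and $\lambda_e=-\mu_e$ if it is odd. Discordant links join weights of opposite signs, and concordant links join positive weights. Hence $C$ is potential. So $u$ is tame. \qed

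The games of Lemma 2 do have Bayesian equilibria, for the reason given by Simon (2003). The payoff at each information set depends on the behaviour at finitely many others, so the Fan--Glicksberg fixed point theorem applies to the product of all the simplices of mixed actions. In the game of Theorem 1 none of these equilibria is measurable.

\section{Harsanyi $\epsilon$-equilibria}

Player $i$ {\em influences} player $j$ if there is an arrow from a switch of $i$ to a switch of $j$. {\em Until Theorem 2 we assume that $n\ge2$ and that this directed graph on the players is strongly connected}, and we fix a Bayesian game based on $u$.

Call a switch {\em sensitive} if an arrow enters it, {\em effective} if an arrow leaves it, and {\em live} if it is both. Tameness speaks only of the live switches. The next lemma shows that they control the rest.

{\bf Lemma 7:} The live switches form one component, and every player has a live switch. Every effective switch has an arrow to a live one, and every sensitive switch has an arrow from a live one. Every insensitive switch is the composition of two sensitive switches of the same player, suitably oriented.

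{\bf Proof:} Given two non-constant functions on a set, some pair of points is separated by both. Indeed, let the first separate $a$ and $b$. If the second does not, it separates both from some $c$, and the first separates $c$ from $a$ or from $b$. Apply this to functions of $a_k\in A_k$ of the forms $\Delta_eu_k(a_k,c)$ and $\Delta_fu_j(a_k,c')$, where $j$ owns $f$. It shows that if $e$ has an arrow to some switch of player $k$, and $f$ has an arrow from some switch of $k$, then $e\to e'\to f$ for a single switch $e'$ of $k$. In particular every player has a live switch.

Let $e$ be effective and $f$ sensitive. Take a path of players from one that $e$ affects to one that affects $f$, and apply the last observation at each player in turn. We get a directed walk from $e$ to $f$ with at least one inner vertex, and inner vertices are live. This proves all but the last statement. For that, note that being joined by an insensitive switch, or being equal, is an equivalence relation on $A_i$ with at least two classes. Pass through another class. \qed

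The complementary case reduces to the monotone iteration familiar from Vives (1990).

{\bf Lemma 8:} If the live component is complementary, there are $\epsilon$-equilibria for all $\epsilon>0$.

{\bf Proof:} All directed walks from a fixed live switch to a given live switch have the same sign. Reverse the switches for which it is negative. Now all labels between live switches are positive.

Along an insensitive switch the difference of $U_i(\sigma)$ does not depend on $\sigma$. So at each point of $\Omega$ player $i$ can keep, measurably, one best action from each class of the equivalence relation above and discard the others. For $a\in A_i$ let $Q_i(a)$ be the vector of all numbers $\Delta_fu_j(a,c)$, where $f$ is a live switch of a player $j\ne i$ and $c$ is a context. Two kept actions are joined by a sensitive switch $e$. If $e$ is ineffective then $\Delta_eQ_i=0$. If $e$ is live then $\Delta_eQ_i\ge0$, and $\Delta_eQ_i\ne0$ by Lemma 7. So the values of $Q_i$, which we call levels, are totally ordered on the kept actions. When the other players move to higher levels, the gain from every live switch weakly increases. Hence the lowest level of a best reply is monotone in the levels of the others.

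Let $\sigma^0$ use kept actions of lowest level, and let $\sigma^{k+1}$ consist of pure kept best replies of lowest level to $\sigma^k$. The levels increase with $k$, so almost surely they are eventually constant. Where $\sigma^k$ and $\sigma^{k+1}$ have the same levels they differ only by ineffective switches. So the regrets in $\sigma^{k+1}$ tend to $0$. \qed

For the other two cases we smooth the best replies. For $\beta>0$ and $v\in\R^{A_i}$ let $\Lambda(v)$ be the mixed action with probabilities proportional to $\exp(\beta v_a)$. It maximises expected payoff plus $1/\beta$ times entropy, so against $v$ it loses at most $\beta^{-1}\log|A_i|$. Its derivative is a sum over the switches of $i$:
\begin{equation}\label{logit}
\ip{\Lambda'(v)h}{h'}=\beta\sum_e\Lambda(v)_{e^+}\Lambda(v)_{e^-}\,\Delta_eh\,\Delta_eh'.
\end{equation}

{\bf Lemma 9:} If the live component is zero-sum, there are $\epsilon$-equilibria for all $\epsilon>0$.

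{\bf Proof:} On the Hilbert space $\bigoplus_iL^2(\cF_i;\R^{A_i})$ let $\Gamma(v)=v-U(\Lambda(v))$. It suffices to find a zero of $\Gamma$ for each $\beta$. The map $\Gamma$ is Lipschitz. By dominated convergence it has directional derivatives $\Gamma'(v)=I-U'\Lambda'$.

By (\ref{logit}), $\Lambda'=B^*B$, where $(Bh)_e=r_e\Delta_eh_i$ for a switch $e$ of $i$, and $r_e$ is $\cF_i$-measurable with $0\le r_e\le\sqrt\beta$. The operator $K=BU'B^*$ is given by
$$(Ky)_e=r_e\sum_f\E[\bar w(f,e)\,r_fy_f\mid\cF_i].$$
Here $f$ runs over the switches of the other players, and $\bar w$ is the average of $w_c$ over the contexts determined by $\Lambda(v)$ and $s$. The block of $K$ on the live switches is antisymmetric for the inner product $\sum_e\lambda_e\E[y_ey'_e]$. So on this block $I-K$ has an inverse of norm at most $1$ for that product. The rows of insensitive switches and the columns of ineffective switches vanish. Solving first for the insensitive, then the live, then the remaining coordinates, we see that $I-K$ has an inverse bounded independently of $v$. Hence $\Gamma'(v)$ has the inverse $I+U'B^*(I-K)^{-1}B$, with norm at most some $M$ independent of $v$.

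By Ekeland (1974), a continuous non-negative function $\psi$ on a complete metric space has, for every $\delta>0$, a point $v$ with $\psi(v')\ge\psi(v)-\delta\,{\rm dist}(v,v')$ for all $v'$. Take $\psi=\|\Gamma\|$, $\delta=1/(2M)$ and $v'=v-t\,\Gamma'(v)^{-1}\Gamma(v)$ with $t\downarrow0$. Then $(1-t)\|\Gamma(v)\|+o(t)\ge(1-t/2)\|\Gamma(v)\|$, so $\Gamma(v)=0$. \qed

In the potential case a player whose switches have different weights turns out to respond to a single number. This lets us recover a potential function.

{\bf Lemma 10:} Let the live component be potential. There are a function $\Phi$ on $A\times S$, maps $p_i,q_i:A_i\to\R^{d_i}$ and $\phi_i:A_{-i}\times S\to\R^{d_i}$, and a division of the players into {\em leaders} and {\em adversaries}, with the following properties.

(a) For each switch $e$ of $i$, $\Delta_e\Phi=\ip{\Delta_eq_i}{\phi_i}$, and $\Delta_eu_i-\ip{\Delta_ep_i}{\phi_i}$ depends only on the state.

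(b) For each $i$, either $q_i$ is a scalar multiple of $p_i$ or $d_i=1$.

(c) For an adversary $j$, $\phi_j$ does not depend on the actions of the other adversaries.

(d) There is $\eta>0$ such that for every leader $i$ and $\delta\in\R^{d_i}$ the numbers $\ip{\Delta_ep_i}{\delta}\ip{\Delta_eq_i}{\delta}$ are non-negative, with sum over $e$ at least $\eta\max_e\ip{\Delta_ep_i}{\delta}^2$.

{\bf Proof:} Fix $i$. For $a\in A_i$ define vectors indexed by the live switches $f$ of players $j\ne i$ and by contexts:
$$P(a)=\big(\Delta_fu_i(a,c)\big),\qquad Q(a)=\big(\lambda_f\Delta_fu_j(a,c)\big).$$
By Lemma 7, $\Delta_eP=0$ exactly when $e$ is insensitive, and $\Delta_eQ=0$ exactly when $e$ is ineffective. For live $e$ we have $\Delta_eQ=\lambda_e\Delta_eP$. So $\Delta_eQ$ is a multiple of $\Delta_eP$ whenever $\Delta_eP\ne0$. Fix a live switch $e_0=(a,a')$. Let $Q_0$ be $Q-\lambda_{e_0}P$ minus the constant that makes it vanish at $a$ and $a'$. If $P(x)$ is off the line through $P(a)$ and $P(a')$, then $Q_0(x)$ is a multiple of both $P(x)-P(a)$ and $P(x)-P(a')$, so it is zero.

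{\em Case 1: there is such an $x$.} Let $P(x')$ lie on the line. It differs from $P(a)$ or from $P(a')$, say from $P(a)$. Then it is off the line through $P(a)$ and $P(x)$, so $Q_0(x')=0$ as well. Thus $Q_0=0$, and every sensitive switch of $i$ is live with weight $\lambda_{e_0}$. Let $p_i$ send each action to its unit vector in $\R^{A_i}$, let $q_i=\lambda_{e_0}p_i$, and let $\phi_i$ have the coordinates $u_i(a_i,\cdot)-u_i(a,\cdot)$.

{\em Case 2: there is none.} Each $P(x)$ differs from $P(a)$ or from $P(a')$, so each $Q_0(x)$ is a multiple of $\Delta_{e_0}P$. Hence there are real functions $p_i,q_i$ with $\Delta_eP=\Delta_ep_i\cdot\Delta_{e_0}P$ and $\Delta_eQ=\Delta_eq_i\cdot\Delta_{e_0}P$. Let $\phi_i=\Delta_{e_0}u_i$. The function $\Delta_eu_i-\Delta_ep_i\cdot\phi_i$ is unchanged by live switches and by ineffective switches of the others, and so by all their switches, by Lemma 7.

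In both cases (b) and the second part of (a) hold, and $\Delta_eq_i=\lambda_e\Delta_ep_i$ for live $e$. Put $\tilde u_i=\ip{q_i}{\phi_i}$. We claim that $\Delta_e\Delta_f\tilde u_i=\Delta_e\Delta_f\tilde u_j$ for all switches $e$ of $i$ and $f$ of $j\ne i$. If both are live, this is the hypothesis. If $e$ is sensitive but ineffective, then $i$ is in Case 2, $\Delta_eq_i=0$ and $\Delta_e\phi_j=0$, so both sides vanish. The same goes for $f$. So the claim holds for sensitive switches, and by Lemma 7 for all. By Monderer and Shapley (1996), these equalities are exactly the condition for there to be, in each state, a function $\Phi$ with $\Delta_e\Phi=\Delta_e\tilde u_i$ for all $i$ and all switches $e$ of $i$. This completes (a).

The adversaries are the players with a live switch of negative weight. Suppose that $\Delta_e\Delta_f\Phi=\ip{\Delta_eq_i}{\Delta_f\phi_i}$ is not zero, where $e,f$ are switches of adversaries $i\ne j$. If $i$ is in Case 1 then $e$ is sensitive, so it is live and of negative weight. If $i$ is in Case 2 we can replace $e$ by a live switch of negative weight, and the product remains non-zero. Do the same for $f$. We get an arrow between two switches of negative weight, which is excluded. So $\Delta_e\Phi$ does not depend on the other adversaries. These differences determine $\phi_i$, which gives (c).

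Property (d) is clear in Case 1. In Case 2, $\Delta_ep_i\,\Delta_eq_i$ is positive for live $e$ and zero otherwise, and $\delta$ is a scalar. \qed

{\bf Lemma 11:} If the live component is potential, there are $\epsilon$-equilibria for all $\epsilon>0$.

{\bf Proof:} Let $Z_i=\E[\phi_i(\sigma_{-i},s)\mid\cF_i]$. By (a), up to a term independent of $a_i$,
$$U_i(\sigma)(a_i)=\ip{p_i(a_i)}{Z_i}+b_i'(a_i),$$
where $b_i'$ is bounded, $\cF_i$-measurable and independent of $\sigma$. Fix $\beta$. For $z\in\R^{d_i}$ put
$$\sigma_i[z]=\Lambda\big(\ip{p_i(\cdot)}{z}+b_i'\big),\qquad g_i(z)=\sum_a\sigma_i[z](a)\,q_i(a).$$
These depend also on the point of $\Omega$, through $b_i'$. By (\ref{logit}),
\begin{equation}\label{gprime}
g_i'(z)\delta=\beta\sum_e\sigma_i[z](e^+)\,\sigma_i[z](e^-)\,\ip{\Delta_ep_i}{\delta}\,\Delta_eq_i.
\end{equation}
By (b) this matrix is symmetric. So $g_i$ is the gradient of a function $G_i$ with $G_i(0)=0$.

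Let each leader choose an $\cF_i$-measurable $z_i$ with $|z_i|\le\max|\phi_i|$, and play $\sigma_i[z_i]$. By (c) this determines $Z_j$ for each adversary $j$, who plays $\sigma_j[Z_j]$. By (a) and (c), the function $\Phi_0=\Phi-\sum_j\ip{q_j}{\phi_j}$ does not depend on the actions of the adversaries. Here and below $j$ runs over adversaries and $i$ over leaders. Define the bounded functional
$$J(z)=\E\Big[\Phi_0(\sigma,s)+\sum_jG_j(Z_j)-\sum_i\big(\ip{z_i}{g_i(z_i)}-G_i(z_i)\big)\Big].$$

Put $\delta_i=Z_i-z_i$. Then $z+t\delta$ is admissible for $0\le t\le1$, and the second derivative of $J(z+t\delta)$ in $t$ is bounded by a constant $M$ independent of $z$. Consider the first derivative at $t=0$. As $g_j(Z_j)$ is $\cF_j$-measurable, the first two terms of $J$ give the derivative of $\E\,\Phi(\sigma,s)$ with the strategies of the adversaries held fixed. By (a) this is $\sum_i\E\ip{g_i'(z_i)\delta_i}{Z_i}$. The last term gives $-\sum_i\E\ip{g_i'(z_i)\delta_i}{z_i}$. So the derivative is
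$$\sum_i\E\ip{g_i'(z_i)\delta_i}{\delta_i}\ \ge\ \eta'\sum_i\E\max_e\ip{\Delta_ep_i}{\delta_i}^2.$$
Here $\eta'>0$ is independent of $z$, by (\ref{gprime}), (d), and a uniform positive lower bound on the probabilities $\sigma_i[z_i](a)$.

Choose $z$ with $J(z)>\sup J-t^2$. Comparing with $z+t\delta$ shows that the derivative is at most $(M+1)t$. The regret of an adversary is at most $\beta^{-1}\log|A_j|$. That of a leader is at most $\beta^{-1}\log|A_i|+\E\max_e|\ip{\Delta_ep_i}{\delta_i}|$. Take $\beta$ large and then $t$ small. \qed

{\bf Theorem 2:} If $u$ is tame, every Bayesian game based on $u$ has Harsanyi $\epsilon$-equilibria for all $\epsilon>0$.

{\bf Proof:} Divide the players into the strongly connected blocks of the influence graph, ordered so that no block influences an earlier one. Treat the blocks in turn. Realise the actions of the earlier blocks by independent randomisation that the current block does not observe, fix arbitrary actions for the later blocks, and regard all these actions as part of the state. This gives a Bayesian game for the current block. Its switch graph is the part of the original graph on the switches of the block, so its base game is tame. A block of one player has a best reply, and for a larger block Lemmas 7, 8, 9 and 11 give an $\epsilon$-equilibrium. The regrets in a block do not depend on what the later blocks do. \qed

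\section{Applications}

Theorems 1 and 2 reduce the question of existence to an inspection of the payoffs. In the first three examples every action set is $\{0,1\}$.

{\bf Example 1:} Let $n=2$, $S=\{-1,1\}$, $u_1=a_1a_2$ and $u_2=s\,a_1a_2$. One state gives a coordination game and the other a zero-sum game. There is a negative cycle, and no weights suit both states. So this game is not tame.

{\bf Example 2:} Three firms decide whether to enter a market. Each has a private cost of entry, and $u_i=-a_i\sum_{j\ne i}c_{ij}a_j$ with $c_{ij}>0$. All labels are negative, so the single component is neither complementary nor zero-sum. Thus $\epsilon$-equilibria exist under every common prior and for all $\epsilon>0$ if and only if
$$c_{12}c_{23}c_{31}=c_{21}c_{32}c_{13}.$$

{\bf Example 3:} Players 1 and 2 each receive $a_1a_2+a_2a_3+a_3a_4$, and players 3 and 4 each receive its negative. The game is not tame, since whichever team has the negative weights has an arrow within it. The private benefits can be added, with the appropriate signs, to the common objective without changing any incentive. So there is a zero-sum Bayesian game between two teams of two with no $\epsilon$-equilibrium for some $\epsilon>0$. A team facing a single opponent is always tame.

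Call $u$ {\em supermodular} if the action sets can be totally ordered so that all labels are positive when the switches point upwards.

{\bf Corollary 1:} Fix $n\ge2$, the set $S$, and action sets with at least two elements each. If $n=2$, $|S|=1$ and one player has exactly two actions, every base game is tame. In all other cases, outside a proper algebraic subset of the space of payoffs, a base game is tame if and only if it is supermodular.

{\bf Proof:} In the first case let $e$ be the only switch of the player with two actions. A component with more than one vertex consists of $e$ and the switches $f$ joined to it in both directions. Take $\lambda_e=1$ and $\lambda_f=w(f,e)/w(e,f)$.

In the other cases we may assume that no $w_c(e,f)$ vanishes, so that all switches are live and form one component. If this component is zero-sum or potential, then along every closed walk of links of even length the product of the $\alpha$'s equals that of the $\beta$'s. If $n\ge3$ or $|S|\ge2$, go from $e$ to $f$ and back in two different contexts. Otherwise go round four distinct switches. Either way the numbers involved are linearly independent forms in the payoffs, so the equation is not an identity. Where it fails, tame means complementary. Then the levels in the proof of Lemma 8 order the actions as required. A supermodular game is clearly tame. \qed

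The classification extends to a continuum of actions.

{\bf Corollary 2:} Let the $A_i$ be compact metric spaces, let $S$ be finite and let $u$ be continuous. Consider the Bayesian games in which each $b_i$ takes finitely many values, all continuous functions on $A_i$. They all have $\epsilon$-equilibria for every $\epsilon>0$ if and only if every restriction of $u$ to finite action sets is tame.

{\bf Proof:} If the restrictions are tame, apply Theorem 2 to fine enough finite nets and use uniform continuity. Conversely, let the restriction to finite sets $A_i'$ not be tame, and take the game and the $\epsilon$ of Theorem 1. Extend its benefits continuously to $A_i$ and subtract $K\,{\rm dist}(a_i,A_i')$. In an $\frac\epsilon2$-equilibrium of the new game the expected distance to $A_i'$ is $O(1/K)$. Deviations within $A_i'$ carry no penalty. So for large $K$, rounding each action to a nearest point of $A_i'$ would give an $\epsilon$-equilibrium of the game of Theorem 1. \qed

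{\bf Example 4:} Let $n\ge3$ firms choose quantities $a_i\in[0,1]$ with sum $Q$. Firm $i$ receives $a_iP(Q)$ minus a private continuous cost, as in Corollary 2. Let $P$ be twice continuously differentiable, with $P'(Q)+tP''(Q)<0$ for $t\in[0,1]$ and $Q\in[0,n]$, so that quantities are strategic substitutes. Then $\epsilon$-equilibria always exist if and only if $\kappa=P''/P'$ is constant, that is, $P$ is linear or is an exponential plus a constant.

To see this, let the switches point upwards. All labels are negative, so a restriction with at least two actions for each firm is tame only if it is potential. The ratio $w_c(f,e)/w_c(e,f)$ is then independent of $c$. Shrinking $e$ and $f$ to points $a_1\ne a_2$ shows that $(1+a_1\kappa(Q))/(1+a_2\kappa(Q))$ does not depend on the output of the other firms. So $\kappa$ is constant on $[a_1+a_2,\,a_1+a_2+n-2]$, and hence on $[0,n]$. Conversely, if $\kappa$ is constant, the mixed derivative of $u_i$ in $a_i$ and $a_j$ is $P'(0)(1+\kappa a_i)\exp(\kappa Q)$. Then the positive weights
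$$\lambda_e=\int_{e^-}^{e^+}\exp(\kappa t)\,dt\Big/\int_{e^-}^{e^+}(1+\kappa t)\exp(\kappa t)\,dt$$
make every restriction potential.

\section{Conclusion: open questions}

What happens without private benefits? Theorem 2 still applies. But Lemma 2 uses the benefits to bring every switch into play, and without them a game may be protected by an action profile that is an equilibrium in every state. We do not know which base games have $\epsilon$-equilibria under all information about the state alone.

Which information structures give $\epsilon$-equilibria for all payoffs? Absolute continuity, nested information and hyperfiniteness are each sufficient. The structure that we obtain in Theorem 1 depends on the base game, and our proof suggests no necessary and sufficient condition on that side.

How large can $\epsilon$ be in Theorem 1? The proof passes through several limits and gives no useful value. In Example 2 the best value tends to $0$ as the coefficients approach a solution of $c_{12}c_{23}c_{31}=c_{21}c_{32}c_{13}$. At what rate does it do so?

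\section{References}

\begin{description}

\item[Anagnostides, I. et al.\ (2023)], Algorithms and Complexity for Computing Nash Equilibria in Adversarial Team Games, arXiv:2301.02129.

\item[Anagnostides, I., Panageas, I., Sandholm, T. and Yan, J. (2026)], The Computational Complexity of Team Zero-Sum Games, arXiv:2606.16139.

\item[Batu, T., Simon, R. S. and Tomkowicz, G. (2021)], A Continuous Paradoxical Colouring Rule Using Group Action, arXiv:2106.02084.

\item[Bernasconi, M. and Castiglioni, M. (2026)], The Complexity of Min-Max Optimization with Product Constraints, arXiv:2602.04665.

\item[Bernasconi, M., Castiglioni, M., Celli, A. and Hollender, A. (2026)], The Complexity of Min-Max Optimization for Quadratic Polynomials, arXiv:2606.17000.

\item[Dubey, P., Haimanko, O. and Zapechelnyuk, A. (2006)], Strategic Complements and Substitutes, and Potential Games, {\em Games and Economic Behavior}, Vol. 54, pp. 77-94.

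\item[Einy, E. and Haimanko, O. (2020)], Equilibrium Existence in Games with a Concave Bayesian Potential, {\em Games and Economic Behavior}, Vol. 123, pp. 288-294.

\item[Ekeland, I. (1974)], On the Variational Principle, {\em J. Math. Anal. Appl.}, Vol. 47, pp. 324-353.

\item[Harsanyi, J. (1967)], Games with Incomplete Information Played by Bayesian Players, {\em Management Science}, Vol. 14, pp. 159-182.

\item[Hellman, Z. (2014)], A Game with No Bayesian Approximate Equilibria, {\em Journal of Economic Theory}, Vol. 153, pp. 138-151.

\item[Hellman, Z. and Levy, Y. J. (2017)], Bayesian Games with a Continuum of States, {\em Theoretical Economics}, Vol. 12, pp. 1089-1120.

\item[Hellman, Z. and Levy, Y. J. (2022)], Equilibria Existence in Bayesian Games: Climbing the Countable Borel Equivalence Relation Hierarchy, {\em Mathematics of Operations Research}, Vol. 47, pp. 367-383.

\item[Hollender, A., Maystre, G. and Nagarajan, S. G. (2024)], The Complexity of Two-Team Polymatrix Games with Independent Adversaries, arXiv:2409.07398.

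\item[Jacobovic, R., Levy, Y. J. and Solan, E. (2026)], Bayesian Games with Nested Information, {\em Theoretical Economics}, Vol. 21, pp. 204-240.

\item[Kesten, H. (1959)], Symmetric Random Walks on Groups, {\em Trans. Amer. Math. Soc.}, Vol. 92, pp. 336-354.

\item[Mamer, J. and Schilling, K. (1986)], A Zero-Sum Game with Incomplete Information and Compact Action Spaces, {\em Mathematics of Operations Research}, Vol. 11, pp. 627-631.

\item[Milgrom, P. and Weber, R. (1985)], Distributional Strategies for Games with Incomplete Information, {\em Mathematics of Operations Research}, Vol. 10, pp. 619-632.

\item[Monderer, D. and Shapley, L. (1996)], Potential Games, {\em Games and Economic Behavior}, Vol. 14, pp. 124-143.

\item[Rokhlin, V. A. (1952)], On the Fundamental Ideas of Measure Theory, {\em Amer. Math. Soc. Translations}, No. 71.

\item[Schaefer, T. (1978)], The Complexity of Satisfiability Problems, {\em Proceedings of the Tenth ACM Symposium on Theory of Computing}, pp. 216-226.

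\item[Simon, R. S. (2003)], Games of Incomplete Information, Ergodic Theory, and the Measurability of Equilibria, {\em Israel J. Math.}, Vol. 138, pp. 73-92.

\item[Simon, R. S. and Tomkowicz, G. (2018)], A Bayesian Game without $\epsilon$-equilibria, {\em Israel J. Math.}, Vol. 227, pp. 215-231.

\item[Simon, R. S. and Tomkowicz, G. (2023)], A Measure Theoretic Paradox from a Continuous Colouring Rule, {\em Mathematische Annalen}, doi:10.1007/s00208-023-02644-4.

\item[von Stengel, B. and Koller, D. (1997)], Team-Maxmin Equilibria, {\em Games and Economic Behavior}, Vol. 21, pp. 309-321.

\item[Ui, T. (2016)], Bayesian Nash Equilibrium and Variational Inequalities, {\em Journal of Mathematical Economics}, Vol. 63, pp. 139-146.

\item[Van Zandt, T. (2010)], Interim Bayesian Nash Equilibrium on Universal Type Spaces for Supermodular Games, {\em Journal of Economic Theory}, Vol. 145, pp. 249-263.

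\item[Vives, X. (1990)], Nash Equilibrium with Strategic Complementarities, {\em Journal of Mathematical Economics}, Vol. 19, pp. 305-321.

\end{description}

\end{document}
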